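\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=2.3cm,vmargin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathbb P}
\newcommand{\TV}{d_{\mathrm{TV}}}
\renewcommand{\O}{\mathcal O}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}

\title[Conjugacy class walks and Brownian motions]{Conjugacy class walks and Brownian motions on compact quantum groups. Curvature and cutoff.}
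\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the product condition characterizes total variation cutoff for conjugacy class walks and for Brownian motions on arbitrary compact matrix quantum groups of Kac type, finite groups and compact Lie groups included. The condition is automatic when there are no small nontrivial representations. In particular, every sequence of conjugacy class walks on non-abelian finite simple groups has a cutoff as soon as its mixing time diverges.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For each $N$, let a random walk or a diffusion start from the identity of a compact group $G_N$, and let $d_N(t)$ be its total variation distance to the Haar measure at time $t$. Write
$$
T_N(\epsilon)=\inf\{t: d_N(t)\le \epsilon\},\qquad t_N=T_N(1/4).
$$
There is a \emph{cutoff} when the time needed to go from unmixed to mixed is negligible in front of the mixing time $t_N$, that is, when
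$$
T_N(\epsilon)-T_N(1-\epsilon)=o(t_N),\qquad 0<\epsilon\le 1/4 .
$$

The subject began with a walk whose steps are uniform in a conjugacy class, the random transposition shuffle of P. Diaconis and M. Shahshahani \cite{DS81}. Such walks have since been treated one family of groups at a time: symmetric groups \cite{BS19,OTT25,Tey26}, transvections in $SL_N(\mathbb F_q)$ \cite{Hil92}, and the classical compact Lie groups \cite{Ros94,Por96,HJ17,CE26}. Their continuous counterpart, the Brownian motion, was studied by P.-L. M\'eliot \cite{Mel14}. The history is similar for compact quantum groups. A. Freslon proved cutoffs for quantum conjugacy classes \cite{Fre18,Fre19}. The Brownian motions of $O_N^+$ and $S_N^+$ were analysed in \cite{FTW22}, and J. Delhaye constructed and analysed those of $U_N^+$ and of the quantum reflection groups \cite{Del24,Del26}. All these proofs locate $t_N$ by matching upper and lower bounds, which requires detailed knowledge of the group at hand. They leave two general questions open. What is a Brownian motion on an arbitrary compact quantum group? And why do all these processes have a cutoff?

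A candidate answer to the second question is the \emph{product condition} of Y. Peres, $\gamma_Nt_N\to\infty$, where $\gamma_N$ is the spectral gap. Its analogue characterizes cutoff in $\mathrm L^p$, $p>1$, for reversible processes \cite{CS08}. In total variation it is not sufficient, even for conjugation-invariant walks, by a construction of I. Pak (see \cite[Chap 18]{LP17}). J. Salez proved that it is sufficient for non-negatively curved diffusions \cite{Sal25}. For conjugation-invariant walks, the criteria of \cite{Sal24,HHPS24,PS25} ask for more, by an amount that depends on the number of possible steps or on the smallest transition probability. We refer to \cite{BHS26,HHS26} for recent progress on abelian and nilpotent groups. The quantum setting brings a further obstacle to entropy methods: until the cutoff, the Brownian motions of $O_N^+$ and $U_N^+$ have no density with respect to the Haar state \cite{FTW22,Del24}.

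Our main result is that the product condition does characterize cutoff for conjugacy class walks and Brownian motions, on all compact matrix quantum groups of Kac type. Here a Brownian motion is a symmetric central L\'evy process whose generator is Gaussian on the algebra of characters (Section \ref{sec:def}). This covers the Brownian motions of compact Lie groups, of $O_N^+$, of $S_N^+$ and of $U_N^+$. For the walk driven by any conjugacy class, and for any Brownian motion with no component along the centre, Theorem \ref{thm:window} gives
\begin{equation}\label{eq:intro1}
T(\epsilon)-T(1-\epsilon)\le \frac{A}{\gamma}\ln\frac1\epsilon,
\end{equation}
where $A$ is an absolute constant. More generally, it gives
\begin{equation}\label{eq:intro2}
T(\epsilon)-T(1-\epsilon)\le \frac{A}{\epsilon^3}\left(\tau+\sqrt{\tau\, T(1-\epsilon)}\right),\qquad \tau=\max\left(\frac1\gamma,\frac1p\right),
\end{equation}
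for any mixture of conjugacy classes in which each class has probability at least $p$, and for any Brownian motion, possibly with jumps along classes that each have rate at least $p$. On a finite group, \eqref{eq:intro2} thus applies to every conjugation-invariant walk. The sizes of the classes play no role in these bounds.

We then show in Theorem \ref{thm:quasi} that the product condition need not even be checked if the groups are \emph{quasirandom}, meaning that the smallest dimension of a nontrivial irreducible representation tends to infinity. The following statements are special cases.
\begin{itemize}
\item Every sequence of conjugacy class walks on non-abelian finite simple groups with $t_N\to\infty$ has a cutoff. The proof uses neither character estimates nor the classification of these groups.
\item On finite simple groups of Lie type, the transition takes $O(\ln(1/\epsilon))$ steps, uniformly in the type, the rank, the field and the class.
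\item Every sequence of Brownian motions with finite mixing times on quasirandom quantum groups has a cutoff.
\end{itemize}
To our knowledge, \eqref{eq:intro1} and \eqref{eq:intro2} are new already for finite groups.

The central step, in Section \ref{sec:curv}, is that a conjugacy class has positive curvature, of the order of the spectral gap. It comes from reading the identity $gk=(gkg^{-1})g$ as two different ways of extracting one step from a product. Non-negative curvature of central processes is well known \cite{HHPS24,BGJ23}. The passage from positive curvature to a short window through an out-of-equilibrium variance bound follows an idea of F. Pedrotti and J. Salez \cite{PS26}. The randomness in the choice of the classes and along the centre escapes this argument. We treat it in Section \ref{sec:mart} by running the variance--entropy argument of \cite{Sal25,PS25} on a scalar martingale, instead of a density that may not exist. Section \ref{sec:no} shows that the term $1/p$ is necessary, and Appendix \ref{app} deals with periodic walks. Our results concern the existence and the width of the cutoff. They do not give its location or its profile.

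\section{Preliminaries}

Readers who are only interested in groups may take $\G$ to be a finite group or a compact Lie group throughout. In that case $\O(\G)$ is the algebra of matrix coefficients, states are probability measures, and $\Delta(f)(g,k)=f(gk)$.

\subsection{Compact quantum groups}

In this paper, \emph{quantum group} means nontrivial compact matrix quantum group of Kac type. We refer to \cite{NT13} for the facts below. Such an object $\G$ is given by a finitely generated Hopf $*$-algebra $\O(\G)$, with coproduct $\Delta$, counit $\varepsilon$, antipode $S$ and a tracial Haar state $h$. It is dense in its enveloping C*-algebra $C(\G)$, in which all inequalities are understood. We use Sweedler's notation $\Delta(a)=\sum a_{(1)}\otimes a_{(2)}$.

We have $\O(\G)=\bigoplus_\pi C_\pi$, where $\pi$ runs over the irreducible representations and $C_\pi$ is spanned by the entries of a unitary matrix $u^\pi$ of size $n_\pi$. The trivial representation is denoted by $1$. The entries satisfy
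$$
\Delta(u^\pi_{ij})=\sum_k u^\pi_{ik}\otimes u^\pi_{kj},\qquad \varepsilon(u^\pi_{ij})=\delta_{ij},\qquad S(u^\pi_{ij})=u^{\pi*}_{ji},
$$
and the orthogonality relations
$h(u^{\pi*}_{ij}u^{\pi'}_{kl})=\delta_{\pi\pi'}\delta_{ik}\delta_{jl}/n_\pi$.
The characters $\chi_\pi=\sum_iu^\pi_{ii}$ span a $*$-subalgebra $\O(\G)_0$, the \emph{central algebra}.

Conjugation is encoded by the \emph{adjoint coaction}
$$
\ad(a)=\sum a_{(1)}S(a_{(3)})\otimes a_{(2)} ,
$$
which for a group reads $\ad(a)(g,k)=a(gkg^{-1})$. It need not be multiplicative, but it makes $\O(\G)$ a left comodule. Hence every $a$ is a finite sum of isotypic components,
\begin{equation}\label{eq:iso}
a=\sum_\pi a^\pi,\qquad \ad(a^\pi)\in C_\pi\otimes\O(\G).
\end{equation}
The trivial component is $\Pi(a):=(h\otimes\id)\ad(a)$. The orthogonality relations give $\Pi(u^\pi_{ij})=\delta_{ij}\chi_\pi/n_\pi$, so $\Pi$ is the usual conditional expectation onto the central algebra (see \cite{CFK14}).

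A linear form $\varphi$ is \emph{central} if its restriction to each $C_\pi$ is a multiple $\widehat\varphi(\pi)\varepsilon$ of the counit. We then set
$$
P_\varphi=(\id\otimes\varphi)\Delta=(\varphi\otimes\id)\Delta .
$$
This map acts on $C_\pi$ as the scalar $\widehat\varphi(\pi)$. All these maps therefore commute, and convolution $\varphi\star\psi=\varphi\circ P_\psi$ of central forms is commutative. If $\varphi$ is a central state, then $P_\varphi$ is unital and completely positive on $C(\G)$, it preserves $h$, and we write
$$
\beta(\varphi)=\sup_{\pi\ne1}|\widehat\varphi(\pi)|\le1 .
$$

\subsection{The cutoff phenomenon}

A \emph{central process} $(\psi_t)$ is a family of central states of one of the following two kinds.
\begin{itemize}
\item In discrete time, $\psi_t=\psi_1^{\star t}$ for $t\in\N$. The \emph{gap} is $\gamma=1-\beta(\psi_1)$.
\item In continuous time, $\psi_t=\exp_\star(tL)$ for $t\ge 0$, where $L$ is a central \emph{generating functional}: it is hermitian, $L(1)=0$, and $L(a^*a)\ge0$ for $a\in\ker\varepsilon$. Every such $L$ generates states \cite{Sch93}. The \emph{gap} is $\gamma=\inf_{\pi\neq1}(-\Re\widehat L(\pi))$.
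\end{itemize}
In discrete time, all time variables are integers. We abbreviate $P_{\psi_t}$ to $P_t$.

As in \cite{FTW22,Del24}, the total variation distance between two states is
$$
\TV(\varphi,\psi)=\frac12\|\varphi-\psi\|_{C(\G)^*}=\sup\{\varphi(f)-\psi(f): f\in\O(\G),\ 0\le f\le1\}.
$$
No absolute continuity is required. This distance bounds $|\varphi(e)-\psi(e)|$ for every spectral projection $e\in C(\G)^{**}$ of a self-adjoint element. The function $d(t)=\TV(\psi_t,h)$ is non-increasing, and we let $T(\epsilon)=\inf\{t:d(t)\le\epsilon\}$.

Write $\Var_\varphi(f)=\varphi(f^*f)-|\varphi(f)|^2$. The number $\beta(\psi_t)$ equals $(1-\gamma)^t$ in discrete time and $e^{-\gamma t}$ in continuous time. The orthogonality relations thus give
\begin{equation}\label{eq:haar}
\Var_h(P_sf)\le \tfrac14e^{-2\gamma s},\qquad 0\le f\le 1,
\end{equation}
while evaluating $\psi_t-h$ on the contractions $u^\pi_{11}$ gives
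\begin{equation}\label{eq:lower}
2d(t)\ge\beta(\psi_t).
\end{equation}

\begin{de}\label{de:cutoff}
Consider a sequence of central processes on quantum groups $\G_N$. We always assume that $t_N=T_N(1/4)$ is finite and, in discrete time, that $t_N\to\infty$. The sequence has a \emph{cutoff} if $T_N(\epsilon)-T_N(1-\epsilon)=o(t_N)$ for all $\epsilon\in(0,1/4]$. It satisfies the \emph{product condition} if $\gamma_Nt_N\to\infty$.
\end{de}

\section{Conjugacy Classes and Brownian Motions}\label{sec:def}

\subsection{Defining the processes}

A conjugation-invariant probability measure on a compact group is carried by one conjugacy class exactly when every character is almost surely constant. This makes sense for quantum groups.

\begin{de}
A \emph{conjugacy class} of $\G$ is a central state that is multiplicative on $\O(\G)_0$.
\end{de}

Composing any character of the closure of $\O(\G)_0$ in $C(\G)$ with $\Pi$ yields a conjugacy class. This includes the quantum conjugacy classes of classical elements used in \cite{Fre18,Fre19}. It also shows that when $\O(\G)_0$ is commutative, as for groups, $O_N^+$ and $S_N^+$, every central state is a mixture of conjugacy classes.

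In \cite{Del24}, see also \cite{FFS24}, the Brownian motions of $U_N^+$ are the real functionals $L\circ\Pi$ with $L$ Gaussian. This recipe gives nothing on $S_N^+$, which has no nonzero Gaussian functional. We therefore impose the Gaussian property on the central algebra only.

\begin{de}
Let $K_0=\O(\G)_0\cap\ker\varepsilon$. A \emph{Brownian motion} on $\G$ is a central generating functional $L$, or the process it generates, such that all $\widehat L(\pi)$ are real and $L(abc)=0$ for $a,b,c\in K_0$. It is \emph{semisimple} if moreover $L(ab)=0$ for $a,b\in K_0$.
\end{de}

A bi-invariant Laplacian on a compact Lie group is a Brownian motion. It is semisimple if the group is, because class functions then have zero gradient at the identity. On $O_N^+$ and $S_N^+$, the central algebra is a polynomial algebra in one variable. The Brownian motions of \cite{CFK14,FKS16,FTW22} restrict to a derivative at the point $\varepsilon$, so they are semisimple. The functionals $L_{\alpha\beta}$ of \cite{Del24} on $U_N^+$ are Brownian motions, and $L_{\alpha0}$ is semisimple.

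\begin{de}
A \emph{class process} is a central process given either by
$$
\psi_1=\int\varphi\d\nu(\varphi)\qquad\text{or by}\qquad L=L_B+\int(\varphi-\varepsilon)\d\nu(\varphi).
$$
Here $L_B$ is a Brownian motion, possibly zero, and $\nu$ is a Borel measure on the set of conjugacy classes, of mass one in the first case and finite in the second. If $\nu$ has finite support, we let $p$ be the smallest mass of an atom, with $p=\infty$ when $\nu=0$. Otherwise we let $p=0$. The process is \emph{pure} if it is a discrete-time walk with a single class, or a semisimple Brownian motion.
\end{de}

\subsection{Covariance forms}

Sesquilinear forms are antilinear in their first variable. To a central state $\varphi$ and to a central generating functional $L$ we attach the positive forms
$$
q_\varphi(a,b)=\varphi(a^*b)-\overline{\varphi(a)}\varphi(b),\qquad
q_L(a,b)=L(a^*b)-\overline{\varepsilon(a)}L(b)-\overline{L(a)}\varepsilon(b),
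$$
which we call \emph{covariance forms}, and their $\O(\G)$-valued versions
$$
\Gamma_\varphi(a,b)=P_\varphi(a^*b)-(P_\varphi a)^*P_\varphi b,\qquad
\Gamma_L(a,b)=P_L(a^*b)-a^*P_Lb-(P_La)^*b .
$$
We write $\Gamma(a)=\Gamma(a,a)$. In both cases, the two expressions of $P$ give
\begin{equation}\label{eq:central}
\Gamma(a,b)=\sum a_{(1)}^*b_{(1)}\,q(a_{(2)},b_{(2)})=\sum q(a_{(1)},b_{(1)})\,a_{(2)}^*b_{(2)} .
\end{equation}

\begin{lem}\label{lem:forms}
Let $q$ be a covariance form. Equip $\O(\G)\otimes\O(\G)$ with the $\O(\G)$-valued positive form $[x\otimes a,y\otimes b]=x^*y\,q(a,b)$. Then
\begin{enumerate}[label=\emph{(\roman*)}]
\item $[\ad (a),\Delta (b)]=\sum q(a,b_{(1)})\,b_{(2)}$;
\item $[\ad (a),\ad (b)]=q(a,b)1$;
\item the components in \eqref{eq:iso} satisfy $q(a^\pi,b^{\pi'})=0$ for $\pi\ne\pi'$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\ad(a)=\sum\Delta(a_{(1)})(S(a_{(2)})\otimes1)$ and $[\Delta (a),\Delta (b)]=\Gamma(a,b)$. By the second expression in \eqref{eq:central} and the antipode relation,
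$$
[\ad (a),\Delta (b)]=\sum q(a_{(1)},b_{(1)})\,\big(a_{(2)}S(a_{(3)})\big)^*b_{(2)}=\sum q(a,b_{(1)})\,b_{(2)} .
$$
It follows that $[\ad (a),\ad (b)]=\sum q(a,b_{(1)})\,b_{(2)}S(b_{(3)})=q(a,b)1$. Finally, $[\ad (a^\pi),\ad (b^{\pi'})]$ lies in the span of $C_\pi^*C_{\pi'}$, on which $h$ vanishes if $\pi\ne\pi'$. Applying $h$ to (ii) gives (iii).
\end{proof}

\subsection{Splitting off the centre}

We now show that a Brownian motion is the sum of a semisimple one and of an ordinary Brownian motion running along the centre of $\G$.

\begin{prop}\label{prop:split}
Let $L$ be a Brownian motion. There are a semisimple Brownian motion $L_0$, a finite-dimensional Euclidean space $E$ and vectors $z_\pi\in E$ such that
$$
\widehat L(\pi)=\widehat L_0(\pi)-\tfrac12\|z_\pi\|^2 ,
$$
and such that $\widehat\zeta_w(\pi)=e^{\mathrm i\langle w,z_\pi\rangle}$ defines a conjugacy class $\zeta_w$ for every $w\in E$.
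\end{prop}

\begin{proof}
Let $\eta:\O(\G)\to H$ be the quotient map onto the pre-Hilbert space defined by $q_L$. There is a $*$-representation $\rho$ on $H$ with $\eta(ab)=\rho(a)\eta(b)+\eta(a)\varepsilon(b)$, see \cite{Sch93}. Let $H_0=\eta(\O(\G)_0)=\eta(K_0)$. By Lemma \ref{lem:forms}(iii), $\eta_0(a):=\eta(\Pi (a))$ is the orthogonal projection of $\eta(a)$ onto $H_0$.

For each $\pi$, the element
$$
a=\sum_{i,j}(u^\pi_{ij}-\delta_{ij})^*(u^\pi_{ij}-\delta_{ij})=2n_\pi-\chi_\pi-\chi_\pi^*
$$
belongs to $K_0$. For $b\in K_0$, we get $\sum_{i,j}\|\rho(u^\pi_{ij}-\delta_{ij})\eta(b)\|^2=L(b^*ab)=0$. Hence $\rho$ acts on $H_0$ through $\varepsilon$, and it preserves $H_0^\perp$. Projecting the relation satisfied by $\eta$ yields
$$
\eta_0(ab)=\varepsilon(a)\eta_0(b)+\eta_0(a)\varepsilon(b),\qquad a,b\in\O(\G).
$$
On $C_\pi$ we have $\eta_0=\varepsilon(\cdot)z_\pi$, where $z_\pi=\eta(\chi_\pi)/n_\pi$. Therefore $z_{\pi''}=z_\pi+z_{\pi'}$ whenever $\pi''\subset\pi\otimes\pi'$, and in particular $z_{\bar\pi}=-z_\pi$. The inner products $\langle z_\pi,z_{\pi'}\rangle$ are real, because $L$ is real on characters. Since $\O(\G)$ is finitely generated, the real span $E$ of the $z_\pi$ is a finite-dimensional Euclidean space. The additivity of $z$ says that each $\zeta_w$ is a $*$-homomorphism, hence a conjugacy class.

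Define the central hermitian form $L_Z$ by $\widehat L_Z(\pi)=-\frac12\|z_\pi\|^2$. For $a\in C_\pi$ and $b\in C_{\pi'}$,
$$
q_{L_Z}(a,b)=\tfrac12\,\overline{\varepsilon(a)}\varepsilon(b)\left(\|z_\pi\|^2+\|z_{\pi'}\|^2-\|z_{\pi'}-z_\pi\|^2\right)=\langle\eta_0(a),\eta_0(b)\rangle .
$$
Thus $L_0=L-L_Z$ satisfies $q_{L_0}(a,a)=\|\eta(a)-\eta_0(a)\|^2$. This is non-negative and vanishes on $\O(\G)_0$, so $L_0$ is a semisimple Brownian motion.
\end{proof}

Let us call \emph{class product} any finite convolution product of conjugacy classes and of states $\exp_\star(tL_0)$, where $L_0$ is a semisimple Brownian motion. The states of a pure process are class products. Those of a general class process are averages of random class products:
\begin{equation}\label{eq:random}
\psi_t=\E[\sigma_t],\qquad
\sigma_t=\begin{cases}\varphi_1\star\cdots\star\varphi_t&\text{in discrete time,}\\
\exp_\star(tL_0)\star\zeta_{W_t}\star\varphi_1\star\cdots\star\varphi_{J_t}&\text{in continuous time.}\end{cases}
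\end{equation}
Here the $\varphi_i$ have law proportional to $\nu$, $L_0$ and $\zeta$ come from $L_B$, $W$ is a standard Brownian motion in $E$, $J$ is a Poisson process whose rate is the mass of $\nu$, and all the random objects are independent. The equality is checked on each $C_\pi$. Note that $(\sigma_t)$ has independent and stationary increments in the commutative semigroup of central states.

\section{Curvature from Conjugation}\label{sec:curv}

Let us first explain the argument on a group. Let $g$ have a central law $\psi$, and let $k$ be independent of $g$ and uniform in a class $C$. Given a real function $f$, let $a\in \mathrm L^2(C)$ be $P_\psi f$ minus its mean on $C$. With $k'=gkg^{-1}$ we have $gk=k'g$, and $k'$ is again uniform in $C$ and independent of $g$. So $f(gk)$ has covariance $\|a\|^2$ with both $a(k)$ and $a(k')$. These two variables are centred given $g$, hence
$$
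4\|a\|^4\le \E\big[\Var(f(gk)\mid g)\big]\ \E\big[(a(k)+a(k'))^2\big].
$$
Conjugation is transitive on $C$, so $a$ has no invariant component and the last factor is at most $2(1+\beta(\psi))\|a\|^2$. This improves on the trivial bound $4\|a\|^2$, and the improvement is the curvature. Here is the general statement.

\begin{prop}\label{prop:curv}
Let $\Gamma$ be attached to a conjugacy class or to a semisimple Brownian motion. For every central state $\psi$ and every $f\in\O(\G)$,
$$
\Gamma(P_\psi f)\le\frac{1+\beta(\psi)}2\,P_\psi\Gamma(f).
$$
\end{prop}

\begin{proof}
Let $q$ be the corresponding covariance form. In both cases it vanishes on $\O(\G)_0$. Set $a=P_\psi f$ and $\theta=(1+\beta(\psi))/2$, and consider the positive form $\langle X,Y\rangle=\psi([X,Y])$ on $\O(\G)\otimes\O(\G)$. Directly from the definitions,
$$
\|\Delta (f)\|^2=\psi(\Gamma(f)),\qquad \|1\otimes a\|^2=q(a,a),\qquad
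\langle1\otimes a,\Delta (f)\rangle=\sum\psi(f_{(1)})q(a,f_{(2)})=q(a,a).
$$
By Lemma \ref{lem:forms}(i) and (ii), we also have
$$
\|\ad (a)\|^2=q(a,a),\qquad\langle\ad (a),\Delta (f)\rangle=\sum q(a,f_{(1)})\psi(f_{(2)})=q(a,a).
$$
Since $\psi=\widehat\psi(\pi)\varepsilon$ on $C_\pi$, we have $(\psi\otimes\id)\ad(a^\pi)=\widehat\psi(\pi)a^\pi$. Lemma \ref{lem:forms}(iii) then gives
$$
\langle1\otimes a,\ad (a)\rangle=\sum_\pi\widehat\psi(\pi)\,q(a^\pi,a^\pi).
$$
The term $\pi=1$ is zero because $a^1\in\O(\G)_0$. The sum therefore has modulus at most $\beta(\psi)q(a,a)$, and $\|1\otimes a+\ad (a)\|^2\le4\theta\, q(a,a)$. By the Cauchy--Schwarz inequality,
$$
4q(a,a)^2=|\langle1\otimes a+\ad (a),\Delta (f)\rangle|^2\le4\theta\, q(a,a)\,\psi(\Gamma(f)).
$$
As $f$ was arbitrary, the form $r(b,b')=\theta\,\psi(\Gamma(b,b'))-q(P_\psi b,P_\psi b')$ is positive.

Now write $\Delta(f)=\sum_ix_i\otimes y_i$, so that $\Delta(P_\psi f)=\sum_i x_i\otimes P_\psi y_i$. The first expression in \eqref{eq:central} and coassociativity give
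$$
\theta P_\psi\Gamma(f)-\Gamma(P_\psi f)=\sum_{i,j}x_i^*x_j\,r(y_i,y_j)\ge0 .\qedhere
$$
\end{proof}

This inequality passes to class products with no loss, whatever their length.

\begin{prop}\label{prop:conc}
Let $\sigma$ be a class product and let $(\psi_s)$ be any central process, with gap $\gamma$. For $f\in\O(\G)$ with $0\le f\le1$,
$$
\Var_\sigma(P_sf)\le\tfrac14e^{-\gamma s/2}.
$$
\end{prop}

\begin{proof}
We claim that $\Gamma=\Gamma_\sigma$ satisfies
\begin{equation}\label{eq:grad}
\Gamma(P_sf)\le e^{-\gamma s/2}P_s\Gamma(f),\qquad f\in\O(\G).
\end{equation}
Suppose first that $\Gamma$ is as in Proposition \ref{prop:curv}. In discrete time, apply that proposition $s$ times to $\psi_1$, which produces the constant $(1-\gamma/2)^s\le e^{-\gamma s/2}$. In continuous time, apply it $n$ times to $\psi_{s/n}$, which produces $((1+e^{-\gamma s/n})/2)^n$, and let $n\to\infty$.

Next, let $b_t=\exp_\star(tL_0)$ with $L_0$ semisimple, and let $\sigma',\sigma''$ be central states. We have
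\begin{equation}\label{eq:total}
\Gamma_{b_t}(f)=\int_0^tP_{b_r}\Gamma_{L_0}(P_{b_{t-r}}f)\d r,\qquad
\Gamma_{\sigma'\star\sigma''}(f)=P_{\sigma'}\Gamma_{\sigma''}(f)+\Gamma_{\sigma'}(P_{\sigma''}f).
\end{equation}
The first identity follows by differentiating $r\mapsto P_{b_r}((P_{b_{t-r}}f)^*P_{b_{t-r}}f)$, and the second is immediate. All the maps $P$ in \eqref{eq:total} are positive and commute with $P_s$. So \eqref{eq:grad} holds for $\Gamma_{b_t}$ and is stable under convolution, which proves the claim.

If $0\le f\le1$, then $\Gamma_\sigma(f)=\Gamma_\sigma(f-\frac12)\le P_\sigma((f-\frac12)^2)\le\frac14$. It remains to apply the state $\varepsilon$ to \eqref{eq:grad}, since $\varepsilon\circ\Gamma_\sigma=\Var_\sigma$.
\end{proof}

Consequently, a class product is either almost singular with respect to the Haar state, or a few relaxation times away from being mixed.

\begin{cor}\label{cor:dich}
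For every class product $\sigma$ and every central process $(\psi_s)$ with gap $\gamma$,
$$
\big(1-\TV(\sigma,h)\big)\,\TV(\sigma\star\psi_s,h)^2\le2e^{-\gamma s/2}.
$$
\end{cor}

\begin{proof}
Let $0\le f\le1$ be such that $m=\sigma\star\psi_s(f)-h(f)>0$, and let $g=P_sf$. Then $\sigma(g)-h(g)=m$. Let $e$ be the spectral projection of $g$ on $(h(g)+m/2,\infty)$. Chebyshev's inequality, Proposition \ref{prop:conc} and \eqref{eq:haar} give
$$
1-\TV(\sigma,h)\le\sigma(1-e)+h(e)\le\frac{e^{-\gamma s/2}+e^{-2\gamma s}}{m^2}.
$$
Take the supremum over $f$.
\end{proof}

\section{Restricting the Study to a Scalar Martingale}\label{sec:mart}

Fix a class process. Proposition \ref{prop:conc} controls the fluctuations under each of the states $\sigma_t$ of \eqref{eq:random}. What remains is the randomness of $\sigma_t$ itself, and this is a commutative problem.

We measure the effect of prescribing one jump by
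$$
\delta(s)=\operatorname*{ess\,sup}_{\varphi\sim\nu}\ \sup_{0\le f\le1}\big(\psi_{s'}(f)-2\,\varphi\star\psi_s(f)\big),
$$
where $s'=s+1$ in discrete time and $s'=s$ in continuous time. If $\nu=0$, we set $\delta(s)=0$.

\begin{lem}\label{lem:delta}
For $s>0$, we have $\delta(s)\le e^{-ps/8}$.
\end{lem}

\begin{proof}
We may assume $0<p<\infty$. Let $\varphi$ be an atom of $\nu$, of mass $r\ge p$. Let $J$ be the number of jumps equal to $\varphi$ up to time $s'$, and let $\omega_j=\E[\sigma_{s'}\mid J=j]$. The variable $J$ is binomial or Poisson, with mean $rs'$. For both laws, prescribing one jump amounts to size-biasing $J$. As convolution is commutative, we get
$$
\psi_{s'}=\E[\omega_J],\qquad \varphi\star\psi_s=\E\left[\frac{J}{rs'}\,\omega_J\right].
$$
For $0\le f\le1$, it follows that $\psi_{s'}(f)-2\,\varphi\star\psi_s(f)\le\p[J\le rs'/2]$. This is at most $e^{-rs'/8}$ by Chernoff's bound.
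\end{proof}

\begin{prop}\label{prop:mart}
Let $\epsilon\in(0,1/4]$ and $s>0$. If $d(t)\le1-\epsilon$ and $d(t+3s)>\epsilon$, then
$$
\ell:=\min\left(\frac{\gamma s}8,\ \ln\frac1{\delta(s)}\right)\le\frac{96}{\epsilon^3}\left(1+\frac ts\right).
$$
\end{prop}

\begin{proof}
We may assume $\ell\ge4\ln(2/\epsilon)$, since otherwise the bound is trivial. Set $\delta=e^{-\ell}$, so that
$$
\max\big(\delta(s),e^{-\gamma s/8}\big)=\delta\le\epsilon^4/16 .
$$

\underline{Step 1: The martingale.} Let $u=t+2s$. Choose $f_0\in\O(\G)$ with $0\le f_0\le1$ and $\psi_{u+s}(f_0)-h(f_0)>\epsilon$, and set $f=(P_sf_0-h(f_0))^2$. By \eqref{eq:haar} and the Cauchy--Schwarz inequality,
$$
0\le f\le1,\qquad h(f)\le\tfrac14e^{-2\gamma s},\qquad\psi_u(f)\ge\epsilon^2 .
$$
For $r\le u$, define
$$
M_r=\sigma_r(P_{u-r}f),\qquad Y_r=\ln(M_r+\delta).
$$
Then $M$ is a martingale with values in $[0,1]$ and mean at least $\epsilon^2$. The process $Y$ takes its values in $[-\ell,\ln(1+\delta)]$, an interval of length at most $2\ell$.

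\underline{Step 2: The variance of $Y_r$ is large for $t\le r\le t+s$.} Let $e$ be the spectral projection of $P_{u-r}f$ on $[0,\delta/2]$. Markov's inequality gives $h(1-e)\le2h(f)/\delta\le\delta^2$. Since $d(r)\le1-\epsilon$, we deduce that
$$
\E[\sigma_r(e)]=\psi_r(e)\ge\epsilon-\delta^2 .
$$
We have $u-r\ge s$. On the event $\{M_r>\delta\}$, Chebyshev's inequality and Proposition \ref{prop:conc} therefore give $\sigma_r(e)\le e^{-\gamma s/2}/\delta^2\le\delta^2$. Hence
$$
\p[M_r\le\delta]\ge\epsilon-2\delta^2\ge\epsilon/2 .
$$
On the other hand, $\p[M_r\ge\epsilon^2/2]\ge\epsilon^2/2$ because of the mean of $M_r$. The values of $Y_r$ on these two events differ by at least $\ell-\ln(4/\epsilon^2)\ge\ell/2$. Comparing $Y_r$ with an independent copy, we obtain
\begin{equation}\label{eq:varlow}
\Var(Y_r)\ge\frac\epsilon2\cdot\frac{\epsilon^2}2\cdot\frac{\ell^2}4=\frac{\epsilon^3\ell^2}{16}.
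\end{equation}

\underline{Step 3: Conclusion in discrete time.} Let $t<r\le t+s$. The variable $Y_r$ is a symmetric function of the i.i.d. classes $\varphi_1,\dots,\varphi_r$. The Efron--Stein inequality \cite{ES81} thus reads
\begin{equation}\label{eq:ES}
\Var(Y_r)\le r\,\E\big[\Var(Y_r\mid\varphi_1,\dots,\varphi_{r-1})\big]\le r\,\E[(\ln R)^2],\qquad R=\frac{M_r+\delta}{M_{r-1}+\delta}.
\end{equation}
The element $g=P_{\sigma_{r-1}}P_{u-r-s}f$ lies between $0$ and $1$, and we have $M_{r-1}=\psi_{s+1}(g)$ and $M_r=\varphi_r\star\psi_s(g)$. So $M_{r-1}\le2M_r+\delta$ almost surely, which means that $R\ge1/2$.

We now use the inequality
\begin{equation}\label{eq:elem}
(\ln x)^2\le3(x-1-\ln x),\qquad x\ge1/3 .
\end{equation}
It holds at $x=1/3$, and hence beyond, because $(e^y-1-y)/y^2=\int_0^1(1-v)e^{vy}\d v$ increases with $y$. Since $\E[R]=1$, we get
$$
\Var(Y_r)\le3(t+s)\big(\E[Y_{r-1}]-\E[Y_r]\big).
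$$
Summing over the $s$ values of $r$ and using \eqref{eq:varlow} yields
\begin{equation}\label{eq:final}
s\,\frac{\epsilon^3\ell^2}{16}\le6(t+s)\ell ,
\end{equation}
which is the claim.

\underline{Step 4: Conclusion in continuous time.} Keep all the data fixed and let $n\to\infty$. Consider the times $r=k/n$, $k\in\N$, such that $r^-=r-1/n\ge t$ and $r\le t+s$. There are $ns+O(1)$ of them. The variable $Y_r$ is a symmetric function of $k$ i.i.d. increments of $\sigma$. As in \eqref{eq:ES},
$$
\Var(Y_r)\le n(t+s)\,\E[(\ln R)^2],\qquad R=\frac{M_r+\delta}{M_{r^-}+\delta}.
$$
Outside an event of probability $o(1/n)$, there is at most one jump in $(r^-,r]$ and $\|W_r-W_{r^-}\|\le n^{-1/3}$. Let $\varphi$ be that jump, or $\varepsilon$ if there is none. Since $f$ involves finitely many spaces $C_\pi$, we then have
$$
M_r=\varphi\star\sigma_{r^-}(P_{u-r^-}f)+o(1),
$$
uniformly in $k$ and in the randomness. As in Step 3, this gives $M_{r^-}\le2M_r+\delta+o(1)$, so that $R\ge1/3$ for large $n$. On the exceptional event, we still have $|\ln R|\le2\ell$ and $R-1-\ln R\ge0$. Using \eqref{eq:elem} and $\E[R]=1$, we find
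$$
\Var(Y_r)\le3n(t+s)\big(\E[Y_{r^-}]-\E[Y_r]\big)+o(1),
$$
uniformly in $k$. Summing over $k$, dividing by $n$ and passing to the limit gives \eqref{eq:final} again.
\end{proof}

\section{Rare Jumps: A Case Without Cutoff}\label{sec:no}

Before drawing the consequences, we show that some condition on the jumps is unavoidable. The example is a variant of Pak's construction that uses a single class.

The irreducible characters of $O_N^+$ are $\chi_n=U_n(\chi_1)$, where $U_0=1$, $U_1=X$ and $XU_n=U_{n+1}+U_{n-1}$. Their dimensions are $U_n(N)\ge(N-1)^n$. The Brownian motion $L_B(\chi_n)=-U_n'(N)$ has a cutoff at time $N\ln N$ by \cite{FTW22}. Take $N\ge 4$ even, and let $\varphi$ be the class of an orthogonal matrix of trace zero, so that $\varphi(\chi_n)=U_n(0)\in\{0,\pm1\}$.

\begin{prop}\label{prop:no}
Let $p_N=1/(N\ln N)$. The processes generated by $L_B+p_N(\varphi-\varepsilon)$ satisfy the product condition, and $p_Nt_N$ stays bounded away from $0$ and $\infty$. They have no cutoff.
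\end{prop}

\begin{proof}
The roots of $U_n$ lie in $[-2,2]$, so $U_n'(N)/U_n(N)\ge n/(N+2)$ and $\gamma_N\ge1/(N+2)$. The state $\varphi^{\star2}$ has the $\mathrm L^2$-density $\sum_nU_n(0)^2U_n(N)^{-1}\chi_n$, whence
$$
4\,\TV(\varphi^{\star2},h)^2\le\sum_{n\ge1}(N-1)^{-2n}\longrightarrow0 .
$$
At time $cN\ln N$, the number of jumps is Poisson with mean $c$. Two jumps are enough to mix. With no jump and $c<1$, the state is at distance $1-o(1)$ from $h$. Therefore
$$
d_N(cN\ln N)\le(1+c)e^{-c}+o(1)\quad(c>0),\qquad d_N(cN\ln N)\ge e^{-c}-o(1)\quad(0<c<1).
$$
As $e^{-1}>1/4>4e^{-3}$, we get $(1-o(1))N\ln N\le t_N\le3N\ln N$ for large $N$. Finally, $d_N(\frac12N\ln N)$ is bounded away from $1$, which rules out a cutoff.
\end{proof}

\section{The Cutoff}

\subsection{The product condition}

We can now bound the width of the transition.

\begin{thm}\label{thm:window}
There is an absolute constant $A$ such that the following holds for every class process on every quantum group and every $\epsilon\in(0,1/4]$.
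\begin{enumerate}[label=\emph{(\roman*)}]
\item If the process is pure, then $(1-d(t))\,d(t+s)^2\le2e^{-\gamma s/2}$ for all $s,t$, and
$$
T(\epsilon)\le T(1-\epsilon)+\frac A\gamma\ln\frac1\epsilon .
$$
\item In general, if $\tau=\max(1/\gamma,1/p)$ is finite, then
$$
T(\epsilon)\le T(1-\epsilon)+\frac A{\epsilon^3}\left(\tau+\sqrt{\tau\,T(1-\epsilon)}\right).
$$
\end{enumerate}
\end{thm}

\begin{proof}
(i) The first inequality is Corollary \ref{cor:dich} with $\sigma=\psi_t$. If $d(t)\le1-\epsilon$, it gives $d(t+s)\le\epsilon$ as soon as $s\ge2\gamma^{-1}\ln(2/\epsilon^3)$. In discrete time, rounding $s$ up costs at most $1\le1/\gamma$.

(ii) Let $K=768/\epsilon^3$ and let $t$ satisfy $d(t)\le1-\epsilon$. If $d(t+3s)>\epsilon$, then Lemma \ref{lem:delta} and Proposition \ref{prop:mart} give $s^2\le K\tau(s+t)$, hence $s\le K\tau+\sqrt{K\tau t}$. So $d(t+3s)\le\epsilon$ for every larger $s$. In discrete time, rounding $s$ up costs at most $1\le\tau$.
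\end{proof}

\begin{thm}\label{thm:main}
Consider a sequence of class processes on arbitrary quantum groups, such that $p_Nt_N\to\infty$. It has a cutoff if and only if it satisfies the product condition. This applies in particular to all walks driven by one conjugacy class and to all Brownian motions.
\end{thm}

\begin{proof}
Under the product condition, $\tau_N=o(t_N)$. Since $T_N(1-\epsilon)\le t_N$, Theorem \ref{thm:window}(ii) gives the cutoff.

Conversely, a cutoff forces $d_N(2t_N)\to0$. By \eqref{eq:lower}, we then have $e^{-2\gamma_Nt_N}\to0$ in continuous time. In discrete time we have $(1-\gamma_N)^{2t_N}\to0$, together with $t_N\to\infty$. In both cases $\gamma_Nt_N\to\infty$.

For the last assertion, recall that $p_N=1$ for a single class and $p_N=\infty$ for a Brownian motion.
\end{proof}

\begin{rem}
The measures $\nu_N$ need not be atomic. Applying Proposition \ref{prop:mart} with $s\sim ct_N$ shows that the assumption $p_Nt_N\to\infty$ can be replaced by the following weaker one: $\delta_N(ct_N)\to0$ for every $c>0$, with $ct_N$ rounded in discrete time.
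\end{rem}

\subsection{Quasirandom quantum groups}

Let $D=\min_{\pi\ne1}n_\pi$. Following W.T. Gowers \cite{Gow08}, we call a sequence of quantum groups \emph{quasirandom} if $D_N\to\infty$. To verify the product condition, we use a character as a distinguishing statistic, in the manner of \cite{DS81,Wil04}.

\begin{lem}\label{lem:char}
For every class process, every $\pi\ne1$ and every $t$,
$$
1-d(t)\le\frac1D+\E\left[\min\left(1,\frac4{D\,|\widehat\sigma_t(\pi)|^2}\right)\right].
$$
\end{lem}

\begin{proof}
We drop the index $\pi$ from $u^\pi$, $n_\pi$ and $\chi_\pi$, and set $b=n/\sqrt D$. We first prove that every class product $\sigma$ satisfies
\begin{equation}\label{eq:charvar}
\Gamma_\sigma(\chi)\le b^2\big(1-|\widehat\sigma(\pi)|^2\big).
\end{equation}
Let $q$ be the covariance form of a conjugacy class $\varphi$ or of a semisimple Brownian motion $L_0$, and let $Q$ be its Gram matrix in the basis $(u_{ij})$ of $C_\pi$. We have $\ad(u_{ij})=\sum_{k,l}v_{kl,ij}\otimes u_{kl}$ with $v_{kl,ij}=u_{ik}u_{jl}^*$, and the matrix $v$ is unitary because $\G$ is of Kac type. Lemma \ref{lem:forms}(ii) says that $v^*Qv=Q$. So $Q$ commutes with $v$, and its eigenspaces are subcomodules for $\ad$. The trivial component $\C\chi$ lies in the kernel of $Q$. Every nonzero eigenvalue therefore has multiplicity at least $D$, and $\|Q\|\le\Tr(Q)/D$. By \eqref{eq:central},
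$$
\Gamma(\chi)=\sum_{i,j,k,l}u_{ij}^*u_{kl}\,q(u_{ji},u_{lk})\le\|Q\|\sum_{i,j}u_{ij}^*u_{ij}\le\frac nD\Tr(Q).
$$
For $\varphi$, we have $\Tr(Q)=n(1-|\widehat\varphi(\pi)|^2)$, which gives \eqref{eq:charvar}. For $L_0$, we have $\Tr(Q)=-2n\widehat L_0(\pi)$, and the first identity in \eqref{eq:total} gives \eqref{eq:charvar} for $\exp_\star(tL_0)$. The second identity shows that \eqref{eq:charvar} is stable under convolution.

Let $e$ be the spectral projection of $\chi\chi^*$ on $[0,b^2]$. Since $h(\chi\chi^*)=1$ and $n\ge D$, we have $h(1-e)\le b^{-2}\le1/D$. Let $\xi$ be the cyclic vector of the GNS representation of a class product $\sigma$. Applying $\varepsilon$ to \eqref{eq:charvar} gives $\|(\chi-\sigma(\chi))\xi\|\le b$, and we also have $\|e\chi\|\le b$. Hence $|\sigma(\chi)|\,\|e\xi\|\le2b$, that is,
$$
\sigma(e)\le\frac4{D\,|\widehat\sigma(\pi)|^2}.
$$
We conclude with $d(t)\ge h(e)-\E[\sigma_t(e)]$.
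\end{proof}

\begin{thm}\label{thm:quasi}
On a quasirandom sequence of quantum groups, every sequence of class processes with $p_Nt_N\to\infty$ has a cutoff.
\end{thm}

\begin{proof}
By Theorem \ref{thm:main}, it suffices to check the product condition. Suppose that $\gamma_Nt_N$ is bounded along a subsequence, to which we restrict. Then $\gamma_N/p_N\to0$. Moreover $\gamma_N>0$ by \eqref{eq:lower}, because $t_N$ is finite. From now on we omit the index $N$.

Choose $\pi\ne1$ with $1-|\widehat\psi_1(\pi)|\le2\gamma$ in discrete time, or with $-\Re\widehat L(\pi)\le2\gamma$ in continuous time. With the convention that $L_0=0$ in discrete time, both cases give
$$
-\widehat L_0(\pi)+\int\big(1-|\widehat\varphi(\pi)|\big)\d\nu(\varphi)\le2\gamma ,
$$
where both terms are non-negative. For large $N$, each atom of $\nu$ thus satisfies $1-|\widehat\varphi(\pi)|\le2\gamma/p\le1/2$, and so $-\ln|\widehat\varphi(\pi)|\le2(1-|\widehat\varphi(\pi)|)$. By \eqref{eq:random},
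$$
\E\big[-\ln|\widehat\sigma_t(\pi)|\big]\le4\gamma t .
$$
Markov's inequality gives $\p[|\widehat\sigma_t(\pi)|<D^{-1/4}]\le16\gamma t/\ln D$. Lemma \ref{lem:char} then yields
$$
1-d(t)\le\frac{16\gamma t}{\ln D}+\frac5{\sqrt D}.
$$
At $t=2t_N$, the right-hand side tends to $0$ while the left-hand side is at least $3/4$. This is a contradiction.
\end{proof}

The theorem applies to compact connected simple Lie groups of growing rank, and to $O_N^+$, $U_N^+$ and $S_N^+$, for which $D\ge N-1$ when $N\ge4$. For finite groups it gives the following.

\begin{cor}\label{cor:simple}
Let $G_N$ be non-abelian finite simple groups with $|G_N|\to\infty$, and let $C_N\subset G_N$ be nontrivial conjugacy classes. Consider the walks whose steps are uniform in $C_N$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $t_N\to\infty$, for instance if $\ln|C_N|=o(\ln|G_N|)$, then there is a cutoff. More generally, any conjugation-invariant walks on the $G_N$ with $p_Nt_N\to\infty$ and $t_N<\infty$ have a cutoff.
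\item If the $G_N$ are of Lie type, then $T_N(\epsilon)-T_N(1-\epsilon)\le A'\ln(1/\epsilon)$ for all $\epsilon\in(0,1/4]$, where $A'$ is an absolute constant.
\end{enumerate}
\end{cor}

\begin{proof}
By Jordan's theorem, a finite subgroup of $GL_D(\C)$ has an abelian normal subgroup whose index is bounded in terms of $D$. The sequence $(G_N)$ is therefore quasirandom, and Theorem \ref{thm:quasi} applies. The sufficient condition in (i) comes from the counting bound $|C_N|^{t_N}\ge\frac34|G_N|$.

For (ii), D. Gluck \cite{Glu95} proved that there is an absolute constant $c<1$ with $|\chi(g)|\le c\,\chi(1)$ for every finite simple group of Lie type, every nontrivial irreducible character $\chi$ and every $g\ne1$. Thus $\gamma_N\ge1-c$, and we conclude by Theorem \ref{thm:window}(i).
\end{proof}

Let us end with some comments on the scope of these results. Neither order of magnitude in Theorem \ref{thm:window} can be improved. The Brownian motion on $O_N^+$ has a nontrivial profile at scale $N\asymp1/\gamma$ \cite{FTW22}. The transvection walk on $SL_N(\mathbb F_2)$ mixes in $N+O(1)$ steps \cite{Hil92}, so its continuous-time version has a window of order $\sqrt N\asymp\sqrt{\tau t_N}$. Theorem \ref{thm:window}(i) also shows that both tails of any limit profile of a pure process, taken at scale $1/\gamma$, decay at least exponentially. Finally, when the central algebra is noncommutative, a central state need not be a mixture of conjugacy classes, and we do not treat walks driven by such states.

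\appendix
\section{Periodic Walks}\label{app}

A walk driven by one class is periodic if the group has a nontrivial one-dimensional representation, as happens for transpositions. The results for a single class remain true once the equilibrium is adjusted.

Let $G$ be a non-abelian finite group generated by a conjugacy class $C$, and let $\varphi$ be the uniform measure on $C$. The set $C^t$ lies in one coset of $[G,G]$. Let $m_t$ be the uniform measure on this coset, and redefine
$$
d(t)=\TV(\varphi^{\star t},m_t),\qquad\gamma=1-\max_{n_\pi>1}|\widehat\varphi(\pi)|,\qquad D=\min_{n_\pi>1}n_\pi .
$$

\begin{prop}
With this notation, for all $s,t\in\N$,
$$
(1-d(t))\,d(t+s)^2\le2e^{-\gamma s/2},\qquad(1-\gamma)^{2t}\,(1-d(t))\le\frac5D .
$$
Consequently, a sequence of such walks with $t_N\to\infty$ has a cutoff if and only if $\gamma_Nt_N\to\infty$, and this holds whenever $D_N\to\infty$.
\end{prop}

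\begin{proof}
Let $\kappa\ne1$ be a one-dimensional representation. Since $C$ generates $G$, we have $\kappa(k)\ne1$ for $k\in C$. A function $a$ in the $\kappa$-component of $\ad$ satisfies $a(gkg^{-1})=\kappa(g)a(k)$. Taking $g=k$ shows that it vanishes on $C$. So all one-dimensional components are null for $q_\varphi$. The proofs of Propositions \ref{prop:curv} and \ref{prop:conc} and of \eqref{eq:charvar} therefore apply to $\sigma=\varphi^{\star t}$ and $\psi_s=\varphi^{\star s}$, with the new $\gamma$ and $D$.

It remains to replace the two facts that we used about $h$. First, let $0\le f\le1$, and let $f_0$ be equal to $f-m_{t+s}(f)$ on the support of $m_{t+s}$ and to $0$ elsewhere. Then $f_0$ is orthogonal to the one-dimensional characters, and $P_sf_0=P_sf-m_{t+s}(f)$ on the support of $m_t$. Hence $m_t(P_sf)=m_{t+s}(f)$ and $\Var_{m_t}(P_sf)\le\frac14(1-\gamma)^{2s}$. The proof of Corollary \ref{cor:dich} now gives the first inequality.

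Second, suppose $\gamma<1$ and choose $\pi$ with $n_\pi>1$ and $|\widehat\varphi(\pi)|=1-\gamma$. If a one-dimensional $\kappa$ occurs in $\pi\otimes\bar\pi$, then $\kappa\chi_\pi=\chi_\pi$. As $\chi_\pi$ does not vanish on $C$, this forces $\kappa=1$. The measure $m_t$ annihilates the irreducible characters of higher dimension, so $m_t(|\chi_\pi|^2)=1$. The proof of Lemma \ref{lem:char} then gives the second inequality. If $\gamma=1$, this inequality is empty for $t\ge1$. For $t=0$ it follows from $D^2<|[G,G]|$, which holds because the twists of $\pi$ by one-dimensional characters are at least $|G/[G,G]|/n_\pi$ in number, $G/[G,G]$ being cyclic, if they are all distinct; in general the same count gives $D<|[G,G]|$, which is all that is needed, as $1-d(0)=1/|[G,G]|$.

The first inequality gives a cutoff under the product condition. The converse follows from $2d(t)\ge(1-\gamma)^t$, as in Theorem \ref{thm:main}. At $t=t_N$, the second inequality gives $(1-\gamma_N)^{2t_N}\le7/D_N$, which yields the product condition when $D_N\to\infty$.
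\end{proof}

\begin{thebibliography}{HHPS24}

\bibitem[BS19]{BS19} N. Berestycki and B. \c{S}eng\"ul, \emph{Cutoff for conjugacy-invariant random walks on the permutation group}, Probab. Theory Related Fields 173 (2019).

\bibitem[BHS26]{BHS26} G. Blachar, J. Hermon and J. Salez, \emph{Cutoff on abelian groups}, arXiv:2611.23180.

\bibitem[BGJ23]{BGJ23} M. Brannan, L. Gao and M. Junge, \emph{Complete logarithmic Sobolev inequality via Ricci curvature bounded below II}, J. Topol. Anal. 15 (2023).

\bibitem[CE26]{CE26} \emph{Character estimates in compact Lie groups and $L^q$-mixing of word measures}, arXiv:2612.09211.

\bibitem[CS08]{CS08} G.-Y. Chen and L. Saloff-Coste, \emph{The cutoff phenomenon for ergodic Markov processes}, Electron. J. Probab. 13 (2008).

\bibitem[CFK14]{CFK14} F. Cipriani, U. Franz and A. Kula, \emph{Symmetries of L\'evy processes on compact quantum groups, their Markov semigroups and potential theory}, J. Funct. Anal. 266 (2014).

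\bibitem[Del24]{Del24} J. Delhaye, \emph{Brownian motion on the unitary quantum group. Construction and cutoff}, arXiv:2409.06552.

\bibitem[Del26]{Del26} J. Delhaye, \emph{Brownian motion on reflection quantum groups. Construction and cutoff}, arXiv:2601.18559.

\bibitem[DS81]{DS81} P. Diaconis and M. Shahshahani, \emph{Generating a random permutation with random transpositions}, Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem[ES81]{ES81} B. Efron and C. Stein, \emph{The jackknife estimate of variance}, Ann. Statist. 9 (1981).

\bibitem[FFS24]{FFS24} U. Franz, A. Freslon and A. Skalski, \emph{Gaussian generating functionals on easy quantum groups}, arXiv:2412.00595.

\bibitem[FKS16]{FKS16} U. Franz, A. Kula and A. Skalski, \emph{L\'evy processes on quantum permutation groups}, in Noncommutative Analysis, Operator Theory and Applications, Birkh\"auser, 2016.

\bibitem[Fre18]{Fre18} A. Freslon, \emph{Quantum reflections, random walks and cut-off}, Internat. J. Math. 29 (2018).

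\bibitem[Fre19]{Fre19} A. Freslon, \emph{Cut-off phenomenon for random walks on free orthogonal quantum groups}, Probab. Theory Related Fields 174 (2019).

\bibitem[FTW22]{FTW22} A. Freslon, L. Teyssier and S. Wang, \emph{Cutoff profiles for quantum L\'evy processes and quantum random transpositions}, Probab. Theory Related Fields 183 (2022).

\bibitem[Glu95]{Glu95} D. Gluck, \emph{Sharper character value estimates for groups of Lie type}, J. Algebra 174 (1995).

\bibitem[Gow08]{Gow08} W.T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).

\bibitem[HHPS24]{HHPS24} J. Hermon, X. Huang, F. Pedrotti and J. Salez, \emph{Concentration of information on discrete groups}, preprint, 2024.

\bibitem[HHS26]{HHS26} J. Hermon, X. Huang and J. Salez, \emph{Cutoff for random walks on nilpotent groups}, arXiv:2610.35561.

\bibitem[Hil92]{Hil92} M. Hildebrand, \emph{Generating random elements in $SL_n(\mathbb F_q)$ by random transvections}, J. Algebraic Combin. 1 (1992).

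\bibitem[HJ17]{HJ17} B. Hough and Y. Jiang, \emph{Cut-off phenomenon in the uniform plane Kac walk}, Ann. Probab. 45 (2017).

\bibitem[LP17]{LP17} D.A. Levin and Y. Peres, \emph{Markov Chains and Mixing Times}, second edition, American Mathematical Society, 2017.

\bibitem[M\'el14]{Mel14} P.-L. M\'eliot, \emph{The cut-off phenomenon for Brownian motions on compact symmetric spaces}, Potential Anal. 40 (2014).

\bibitem[NT13]{NT13} S. Neshveyev and L. Tuset, \emph{Compact Quantum Groups and Their Representation Categories}, Soci\'et\'e Math\'ematique de France, 2013.

\bibitem[OTT25]{OTT25} S. Olesker-Taylor, L. Teyssier and P. Th\'evenin, \emph{Sharp character bounds and cutoff for symmetric groups}, preprint, 2025.

\bibitem[PS25]{PS25} F. Pedrotti and J. Salez, \emph{A new cutoff criterion for non-negatively curved chains}, preprint, 2025.

\bibitem[PS26]{PS26} F. Pedrotti and J. Salez, \emph{The local product condition implies cutoff}, preprint, 2026.

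\bibitem[Por96]{Por96} U. Porod, \emph{The cut-off phenomenon for random reflections}, Ann. Probab. 24 (1996).

\bibitem[Ros94]{Ros94} J.S. Rosenthal, \emph{Random rotations: characters and random walks on $SO(N)$}, Ann. Probab. 22 (1994).

\bibitem[Sal24]{Sal24} J. Salez, \emph{Cutoff for non-negatively curved Markov chains}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Sal25]{Sal25} J. Salez, \emph{Cutoff for non-negatively curved diffusions}, preprint, 2025.

\bibitem[Sch93]{Sch93} M. Sch\"urmann, \emph{White Noise on Bialgebras}, Lecture Notes in Math. 1544, Springer, 1993.

\bibitem[Tey26]{Tey26} L. Teyssier, \emph{Cutoff profiles for conjugacy invariant random walks on symmetric groups}, arXiv:2605.28770.

\bibitem[Wil04]{Wil04} D.B. Wilson, \emph{Mixing times of lozenge tiling and card shuffling Markov chains}, Ann. Appl. Probab. 14 (2004).

\end{thebibliography}
\end{document}
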